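# Rigidification of holomorphic germs in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** By work of Favre–Jonsson and Ruggiero, every dominant holomorphic germ of $(\mathbb C^2,0)$ is birationally conjugated to a rigid germ. We determine the dimensions in which this remains true if one allows iterates, and invariant subvarieties in place of fixed points. It is true in dimension $3$ and false in every dimension $d\ge4$. In all dimensions it is true for generic contracting germs. The two-dimensional statement, taken literally, already fails for $d=3$.

## Introduction

This paper deals with the reduction of holomorphic germs $f:(\mathbb C^d,0)\to(\mathbb C^d,0)$ to a normal crossings form. All germs are assumed *dominant*, i.e., $\det df\not\equiv0$. When $f$ is not invertible, the critical set $\mathcal C(f)$ and its preimages obstruct any simple normal form. The germ is called *rigid* if $\bigcup_n f^{-n}\mathcal C(f)$ has simple normal crossings. Favre [Fav] classified contracting rigid germs in dimension $2$, and Ruggiero [Rug2] obtained normal forms in higher dimensions.

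Rigid germs owe much of their importance to the rigidification theorem of Favre–Jonsson [FJ] and Ruggiero [Rug1]: after blowing up, every two-dimensional germ becomes rigid at some fixed point. Abate [Aba, OP12] asked when this holds in dimension $3$. To our knowledge, neither a general theorem nor a counterexample was available for $d\ge3$. Local monomialization [Cut] does not apply, because it modifies source and target independently.

By a *modification* we mean a proper bimeromorphic map $\pi:X\to(\mathbb C^d,0)$ with $X$ smooth. It need not be an isomorphism outside the origin.

**Definition.** A *rigidification* of $f$ consists of a modification $\pi$, an irreducible subvariety $Z\subseteq\pi^{-1}(0)$ and an integer $N\ge1$ such that $\hat f=\pi^{-1}\circ f^N\circ\pi$ has the following properties.

- It is holomorphic at a general point of $Z$, and induces a dominant meromorphic self-map of $Z$.
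- Near a dense Zariski open subset of $Z$ there is a hypersurface $\Delta$, whose components are smooth, transverse and contain this subset, such that $\mathcal C(\hat f)\cup\hat f^{-1}(\Delta)\subseteq\Delta$ near a general point of $Z$.

Thus $\hat f$ acts monomially, up to units, on the equations of $\Delta$, and is unramified outside $\Delta$. When $Z$ is a point, this says exactly that $f^N$ is birationally conjugated to a rigid germ.

Our main results are the following.

**Theorem A.** *Every dominant germ $f:(\mathbb C^3,0)\to(\mathbb C^3,0)$ admits a rigidification.*

**Theorem B.** *For every $d\ge4$ there is a superattracting polynomial germ of $(\mathbb C^d,0)$ with no rigidification. In particular, none of its iterates is birationally conjugated to a rigid germ. For $d=4$ one can take*
$$f(t,x,y,z)=\big(t^3,\ hy^7(x+y)^{14},\ htx^7y^7z^7,\ hz^7(x+y)^{14}\big),\qquad h=xyz(x+y).$$

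Call an irreducible analytic germ $Y$ *invariant* if $f(Y)$ is a Zariski dense subset of $Y$. In the example above, the $t$-axis is invariant and critical. Such a subvariety is present in every counterexample.

**Theorem C.** *In any dimension, a dominant germ whose critical set contains no invariant subvariety of positive dimension admits a rigidification.*

**Corollary D.** *Let $f$ be a contracting germ and $k\ge1$. There are a polynomial germ $g$ with the same $k$-jet as $f$, and an integer $l$, such that every germ with the same $l$-jet as $g$ admits a rigidification.*

**Remark.** Suppose that the map induced on $Z$ has a periodic orbit inside the open set where the above conditions hold. Then an iterate of $f$ is birationally conjugated to a rigid germ. By [Xie], this happens when the induced map is cohomologically hyperbolic. In Theorem C one cannot always take $Z$ to be a point (Example 5.3). In Theorem A one cannot ask both that $Z$ be a point and that $N=1$ (Example 5.4). We do not settle whether $Z$ can always be a point in dimension $3$ when $N$ is free.

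As in [FJ], the proofs start from an invariant valuation. In higher dimensions, eigenvaluations were constructed under additional assumptions in [DF] and [Yos]. We construct one of arbitrary rank, on which all logarithmic Jacobians are non-negative. The main step for Theorem C is to deduce that it attracts nearby valuations. For surfaces such statements are proved on trees and graphs [FJ, GR]. Here we use the Kähler seminorm of [Tem] on forms of every degree. For Theorem A we glue invariant models along the levels of the valuation, in the spirit of [NS]. For Theorem B we use linear recurrences as an obstruction, as was done for degree sequences in [HP]. The germ runs a perturbed Euclidean algorithm on orders of vanishing, and this algorithm never becomes periodic.

Section 1 constructs the valuation, and Section 2 gives two ways to obtain invariant models from it. Section 3 proves Theorem C and its corollary. Section 4 treats dimension $3$, and Section 5 contains the counterexamples.

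## 1 Invariant Valuations

### 1.1 Rigid Charts

Let $d\ge2$ and $R=\mathbb C\{z_1,\dots,z_d\}$, with maximal ideal $\mathfrak m$, order function $\operatorname{ord}$ and fraction field $K$. Set $\varphi=f^*:K\to K$, $J=\det df$ and $dz=dz_1\wedge\dots\wedge dz_d$. Valuations are non-negative on $R$. A *model* is a regular scheme, projective and birational over $\operatorname{Spec}R$; it defines a modification. We use Hironaka's resolution freely.

A *log form* is a form $d\log b_1\wedge\dots\wedge d\log b_k$ with meromorphic $b_i$. For a non-zero log form $\Omega$ of top degree, set $\theta_\Omega=f^*\Omega/\Omega$.

Consider a regular local ring $R\subseteq B\subset K$, essentially of finite type over $R$, and a part $x=(x_1,\dots,x_r)$ of a regular system of parameters. A *monomial* is the product of a unit of $B$ and some $x^\alpha$, $\alpha\in\mathbb Z^r$. We call $(B,x)$ a *chart* if the Jacobian $J_B$ of $\operatorname{Spec}B\to\operatorname{Spec}R$ is a monomial. A chart is *rigid* if $\varphi$ restricts to a local endomorphism of $B$, and $J,\varphi(x_1),\dots,\varphi(x_r)$ are monomials. It is then rigid for all iterates.

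**Lemma 1.1.** *If an iterate of $f$ has a rigid chart dominating $R$, then $f$ admits a rigidification.*

*Proof.* Replace $f$ by this iterate. The ring $B$ is the local ring of a model along a subvariety $Z$ lying over $0$. The Jacobian of the lift is the monomial $JJ_B/\varphi(J_B)$. Take $\Delta=\{x_1\cdots x_r=0\}$. ∎

We shall use three results of Abhyankar [Abh].

- For a valuation dominating a Noetherian local domain, the rational rank plus the residual transcendence degree is at most the dimension.
- A regular local ring that birationally dominates a two-dimensional one, and is essentially of finite type over it, is obtained from it by quadratic transforms.
- The union of an infinite sequence of two-dimensional quadratic transforms is a valuation ring.

### 1.2 Main Theorem

A valuation $V$ on $K$ is *invariant* if $V(\psi)\ge0\iff V(\varphi\psi)\ge0$. Then $\varphi$ induces an increasing injection of the value group. This group has finite rational rank, so its convex subgroups are preserved. We call the quotients of consecutive convex subgroups *levels*. On each level, $\varphi$ acts as multiplication by a positive real number, its *multiplier*.

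**Theorem 1.2.** *There are an invariant valuation $V$, with values in an ultrapower of $\mathbb R$ and $V(\mathfrak m)=1$, and a real number $c\ge1$, with the following properties. Let $\mathfrak p\subset R$ be the prime ideal of elements of infinitely large value.*

1. *If $V(\psi)\ge0$, then $V(\varphi\psi)\ge cV(\psi)$. Equality holds for $\psi\in R\setminus\mathfrak p$.*
2. *No level has a larger multiplier than the top level.*
3. *$V(\theta_\Omega)\ge0$ for every non-zero log $d$-form $\Omega$.*
4. *If $c>1$ and $J\notin\mathfrak p$, then $\mathfrak p=0$.*

*Proof.* In Step 1 we solve a fixed point problem on each model. In Step 2 we pass to the limit.

**Step 1.** Let $\mathcal V$ be the space of real valuations $u$ with $u(\mathfrak m)=1$, with the topology of pointwise convergence. The standard homotopy by Gauss norms
$$u_s(\phi)=\min_\alpha\big(u(\partial^\alpha\phi)+s|\alpha|\big),\qquad 1\le s\le\infty,$$
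contracts $\mathcal V$ to $\operatorname{ord}$.

Let $X$ be a model and $D$ a simple normal crossings divisor containing the exceptional locus, such that $\mathfrak m\mathcal O_X$ defines a divisor supported on $D$. Components of $D$ are *vertical* if they lie over $0$, and *horizontal* otherwise. The valuations of $\mathcal V$ that are monomial on $(X,D)$ form a polyhedral complex $\Sigma$. Evaluation on the components of $D$ gives a continuous retraction $r:\mathcal V\to\Sigma$ [JM, §4], which we extend by homogeneity.

By Izumi's inequality there is $C_X\ge1$ with $\sum_{E\text{ vertical}}\operatorname{ord}_E\le C_X\operatorname{ord}$ on $R$. Let $M_X$ be $C_X$ times the number of components of $D$. Let $\Sigma'\subseteq\Sigma$ be the compact polyhedron where the horizontal weights have sum at most $M_X$. Rescaling the horizontal weights retracts $\Sigma$ onto $\Sigma'$, so $\Sigma'$ is contractible.

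Compose $w\mapsto w\circ\varphi/w(\varphi\mathfrak m)$ with the two retractions. By the Lefschetz theorem, the resulting self-map of $\Sigma'$ has a fixed point $w$. Then $w'=r(w\circ\varphi)$ has the same center as $w$. Its vertical weights are those of $w$ multiplied by some $c_X\ge1$. Its horizontal weights are those of $w$ multiplied by some $\lambda_X\ge c_X$. We can take $\lambda_X=c_X$ unless the horizontal weights of $w$ have sum $M_X$.

For a $d$-form $\Omega$, let $w(\Omega)$ be its value as a section of $K_X+D$. Logarithmic vector fields satisfy $w(\partial b)\ge w(b)$, so log forms have non-negative value. Suppose the divisor of $\Omega$ is supported on $D$. At the center of $w\circ\varphi$, the form $\Omega$ is a monomial times a log form generating $K_X+D$. Pulling back, we get
$$w(f^*\Omega)\ge w'(\Omega).\tag{1.1}$$
As a section of $K_X+D$, the form $dz$ vanishes on every component of $D$. Hence (1.1) gives
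$$w(J)\ge(c_X-1)\,w(dz)+(\lambda_X-c_X)M_X.\tag{1.2}$$

**Step 2.** The pairs $(X,D)$ form a directed set. Choose an ultrafilter containing its final segments. The families $w,c_X,\lambda_X,C_X,M_X$ define a valuation $V$ with values in the ultrapower, and elements $c,\lambda,C,M$ of it. Notice that $C/M$ is infinitesimal.

Fix $\psi\in K^\times$. On sufficiently high pairs, its divisor is supported on $D$, and locally $\psi$ or $1/\psi$ is regular. Then $w(\varphi\psi)=w'(\psi)$. Therefore
$$cV(\psi)\le V(\varphi\psi)\le\lambda V(\psi)\qquad\text{if }V(\psi)\ge0.\tag{1.3}$$
In particular $V$ is invariant, and $\varphi^{-1}(\mathfrak p)=\mathfrak p$.

Let $\psi\in R\setminus\mathfrak p$, and take an integer $k>V(\psi)$. On sufficiently high pairs, the ideal $(\psi)+\mathfrak m^k$ is generated by $\psi$ at the center of $w$. So only vertical components contribute to $w(\psi)$, and $V(\varphi\psi)=cV(\psi)$. Consequently all powers of $c$ lie in the value group, which has finite rational rank. Thus $c$ is algebraic over $\mathbb Q$, hence a real number. This proves (1).

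If $\lambda-c$ is infinitesimal, (2) follows from (1.3). Otherwise $V(J)/M$ is not infinitesimal, by (1.2). Take $\phi\in R$ whose value is non-zero in the top level. Then $V(\phi)/M$ is not infinitesimal, while the vertical contribution to $V(\phi)$ is at most $C\operatorname{ord}\phi$. So $V(\varphi\phi)/(\lambda V(\phi))$ is infinitely close to $1$. Together with (1.3), this proves (2).

For a log form $\Omega$ we have $w'(\Omega)\ge w(\Omega)$ on sufficiently high pairs, so (1.1) gives (3).

Under the assumptions of (4), inequality (1.2) bounds $w(dz)$. Since $w(\partial\phi/\partial z_i)\ge w(\phi)-w(dz)$, the proper ideal $\mathfrak p$ is stable under all partial derivatives. Hence it is zero. ∎

Properties (1)–(3) also hold for $\varphi^N$, with $c^N$ in place of $c$.

## 2 Invariant Charts

In this section $L$ is either $K$ or the residue field of a rigid chart, so $\varphi$ acts on $L$. Charts of $L$ are defined as before, omitting the condition on $J_B$ when $L\ne K$. Let $v$ be a non-trivial real valuation on $L$ with $v\circ\varphi=cv$ for some $c\ge1$.

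A chart is *adapted* if $v$ dominates it and the $v(x_i)$ form a $\mathbb Q$-basis of $v(L^\times)\otimes\mathbb Q$. By resolution and toric blow-ups, any finite subset of $L^\times$ consists of monomials in some adapted chart.

**Definition 2.1.** The valuation $v$ is *stable* if for every finite $S\subset L^\times$ there are an adapted chart $(B,x)$ and $N\ge1$ such that:

- $\varphi^N(B)\subseteq B$, and the $\varphi^N(x_i)$ are monomials;
- $\varphi^n(s)$ is a monomial for all $s\in S$ and $n\ge0$;
- every $s\in S$ with $v(s)\ge0$ lies in $B$.

For $L=K$ and $S=\{J\}$, this provides a rigid chart for $\varphi^N$. A divisorial valuation is stable: take its valuation ring.

### 2.1 Monomial Directions

Given an adapted chart, let $v_B$ be the monomial valuation with weights $\nu=(v(x_1),\dots,v(x_r))$. Then $v_B\le v$ on $B$. An element of $L^\times$ is *exact* if it is a quotient of elements of $B$ on which $v_B=v$. It remains exact in any larger adapted chart where the $x_i$ are monomials.

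**Lemma 2.2.** *Suppose $v(\phi)>0$ for some $\phi\ne0$ in the image of $R$. Suppose there is an adapted chart in which, for every $\psi\in L^\times$, the element $\varphi^n\psi$ is exact for all large $n$. If $r\le3$, then $v$ is stable. For any $r$, if $L=K$, an iterate of $f$ has a rigid chart dominating the given one.*

*Proof.* Fix a finite set $S$, containing $J$ if $L=K$. Enlarging the chart, we can assume that $\varphi^n(s)$ is exact for all $s\in S$ and $n\ge0$.

Multiplication by $c$ on $v(L^\times)\otimes\mathbb Q=\mathbb Q^r$ is semisimple, and its eigenvalues are the conjugates of $c$. For large $n$, the element $c^nv(\phi)=v_B(\varphi^n\phi)$ has coordinates in $\mathbb N^r$, so these coordinates are $O(c^n)$. Hence all conjugates of $c$ have modulus at most $c$. By [Boy], an irreducible integer polynomial with exactly $m$ roots of maximal modulus, one of them real, is a polynomial in the $m$-th power of the variable. So a power of $c$ strictly dominates its other conjugates.

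Let $\sigma\subset\mathbb R^r$ be a rational polyhedral cone, of any dimension, with $\sigma\setminus\{0\}$ in the open positive orthant. Let $B_\sigma$ be the localization of $B[x^\alpha:\alpha|_\sigma\ge0]$ at the prime generated by $\mathfrak m_B$ and the $x^\alpha$ with $\alpha|_\sigma\ne0$. If $\sigma$ is regular, $B_\sigma$ is a chart. It is adapted if moreover $\nu$ is interior to $\sigma$.

Any non-zero $b\in B$ is a finite sum $\sum b_\alpha x^\alpha$ with $b_\alpha\notin(x)$. We have $v_B(b)=v(b)$ exactly when the term of least weight has a unit as coefficient. Thus an exact element is a monomial in $B_\tau$ for every small enough cone $\tau$ around $\nu$.

We can therefore choose $\Phi=\varphi^{m}$ and $\tau$ such that:

- $c^m$ strictly dominates its other conjugates;
- $\Phi$ maps $B$ locally into $B_\tau$;
- the $\Phi(x_i)$ and the $\varphi^k(s)$, for $s\in S$ and $k<m$, are monomials in $B_\tau$, and lie in $B_\tau$ if their value is non-negative.

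The exponents of the $\Phi(x_i)$ define an injective integral map $T$ on weights, with $T\nu=c^m\nu$. If $\sigma\setminus\{0\}$ is interior to $\tau$, then $B_\sigma$ dominates $B_\tau$, and $\Phi$ induces a local homomorphism $B_{T\sigma}\to B_\sigma$. So it suffices to find a regular cone $\sigma$ with $T^n\sigma\setminus\{0\}$ interior to $\tau$ for all $n\ge0$, and $T^n\sigma\subseteq\sigma$ for some $n\ge1$.

The maps $c^{-mn}T^n$ converge to a projection onto the eigenspace $E\ni\nu$. If $c^m$ has degree $1$ or $r$, then $T$ is scalar or $E$ is a line. In both cases any small regular cone with $\nu$ in its interior works. The degree divides $r$, so this covers $r\le3$.

In general, choose $\nu'\in E$ close to $\nu$ with coordinates in $\mathbb Q(c^m)$. The smallest rational subspace containing $\nu'$ is $T$-invariant and meets $E$ in a line. Take a small regular cone around $\nu'$ in this subspace. ∎

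### 2.2 Codimension Two

We consider two situations.

- $L$ is the function field of a surface on which $\varphi$ has non-zero Jacobian, and $v(\mathfrak m)>0$. Set $\eta=1$.
- $L=K$, $d=3$, and the center of $v$ on $R$ is a curve. Set $\eta=d\log t$, where $t\in\mathfrak m$ does not vanish identically on this curve.

**Lemma 2.3.** *In either situation, suppose that $v$ has rational rank one, is not divisorial, and satisfies $v(\theta_\Omega)\ge0$ for all non-zero log forms of top degree. Then $v$ is stable, with $N=1$.*

*Proof.* Let $(B^0,x_0)$ be an adapted chart, and let $B^m$ be its quadratic transforms along $v$, with maximal ideals $\mathfrak m_m$. These rings are two-dimensional, and their union is the valuation ring. The boundary $\{x_0=0\}$ has one or two components in $B^m$. Since the rational rank is one, it has one component for infinitely many $m$, and every element of $L^\times$ is eventually a monomial. Let $\Omega_m$ be a log form generating the logarithmic top forms of $B^m$.

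Choose $B=B^n$ with parameters $(x,y)$ and boundary $\{x=0\}$. Take $n$ so large that $\varphi(B^0)\subseteq B$, that $\varphi(x_0)$, $\theta_{\Omega_0}$ and the elements of $S$ are monomials. We show by induction that $\varphi(B^m)\subseteq B$ for $m\le n$. For $m<n$, we must check that $\varphi(\mathfrak m_m)B$ is principal.

Boundary parameters of $B^m$ are mapped to monomials. So we may assume that $B^m$ has parameters $(x_m,y_m)$ and boundary $\{x_m=0\}$. Write $\varphi(x_m)=x^k\cdot\text{unit}$ and $\varphi(y_m)=x^jy'$, with $y'\equiv y^e\cdot\text{unit}\pmod x$. If the ideal is not principal, then $j<k$ and $e\ge1$. For $e\ge1$, a direct computation gives
$$\frac{f^*(d\log x_m\wedge dy_m\wedge\eta)}{d\log x\wedge dy\wedge\eta}=x^j\big(y^{e-1}\cdot\text{unit}+O(x)\big).\tag{2.1}$$
So the monomial $f^*\Omega_m/\Omega_n=\varphi(\Omega_m/\Omega_n)\,\theta_{\Omega_n}$ has value $v(x^j)$.

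On the other hand, $\mathfrak m_mB$ is generated by a power of $x$. The monomial $\Omega_m/\Omega_n$ lies in this ideal, because $\Omega_m$ is, up to a unit, $y_m$ times a log form. Hence
$$v(x^j)\ge c\,v(\mathfrak m_m)=\min\{v(\varphi x_m),v(\varphi y_m)\}>v(x^j),$$
a contradiction. Thus $\varphi(B)\subseteq B$. Finally $\varphi(x)$ divides $\varphi(x_0)$, so $\varphi$ preserves monomials. ∎

## 3 Generic Germs

### 3.1 Attraction

**Theorem 3.1.** *Let $v$ be a real valuation on $K$ with $v(\mathfrak m)=1$ and $v\circ\varphi=cv$, where $c>1$. Suppose $v(\theta_\Omega)\ge0$ for all non-zero log $d$-forms $\Omega$. Then there is an adapted chart such that, for every $\phi\in R\setminus\{0\}$, we have $v_B(\varphi^n\phi)=v(\varphi^n\phi)$ for all large $n$.*

Set $Fu=c^{-1}u\circ\varphi$. Before the proof, we establish the properties of the Kähler seminorm that we need (compare [Tem]).

Let $u$ be a real valuation on $K$ with $u(\mathfrak m)>0$, and let $\mathbb H_u$ be the completed algebraic closure of $(K,u)$. The algebraic closure of $\mathbb C(z)$ is dense in it. A $\mathbb C$-derivation has *loss* at most $\epsilon$ if $u(\partial a)\ge u(a)-\epsilon$ for all $a$. It is then continuous, so it obeys the chain rule on $K$. For a meromorphic $k$-form, set
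$$u(\omega)=\inf u\big(\omega(\partial_1,\dots,\partial_k)\big),$$
where the $\partial_i$ range over derivations of $\mathbb H_u$ with loss at most $0$. This function is ultrametric, satisfies $u(a\omega)=u(a)+u(\omega)$, and is non-negative on log forms.

Let $k_i\subset\mathbb H_u$ be the algebraic closure of $\mathbb C(z_1,\dots,z_i)$, and set $\rho_i(u)=\sup_{a\in k_{i-1}}u(z_i-a)$. Write $\omega_k=dz_1\wedge\dots\wedge dz_k$.

**Lemma 3.2.** *Under the assumptions of Theorem 3.1:*

1. *$u(f^*\omega)=c\,(Fu)(\omega)$;*
2. *$u(\omega_k)=\rho_1(u)+\dots+\rho_k(u)$;*
3. *if $\omega\ne0$, then $v(\omega)$ is finite and $\liminf_{u\to v}u(\omega)\ge v(\omega)$.*

*Proof.* (1) It suffices to show that the embedding $\mathbb H_{u\circ\varphi}\to\mathbb H_u$ induced by $\varphi$ is onto. Let $f_m$ be the Taylor polynomial of $f$ of order $m$. Since $u(J)<\infty$, Hensel's lemma gives, for large $m$, simple solutions $\zeta_m$ of $f_m(\zeta)=f(z)$ with $\zeta_m\to z$. They are algebraic over $\mathbb C(f(z))$, so the $z_i$ lie in the image.

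(2) We first describe how derivations with values in $\mathbb H_u$ extend. Algebraic extensions do not increase the loss. Indeed, the residue characteristic is zero, so a finite extension of a complete field is a tower of unramified extensions and totally ramified radical ones. Each of these has an orthogonal basis of powers of an element $b$. Differentiating the equation of $b$ gives the required bound on $\partial b/b$.

Next consider $k_{i-1}\subset k_{i-1}(z_i)$. If $\rho_i=\infty$, extend by continuity. Otherwise choose $a_0\in k_{i-1}$ with $u(z_i-a_0)>\rho_i-\epsilon$, and set $\partial z_i=\partial a_0$. Then $\partial(z_i-a)=\partial(a_0-a)$, and $u(a_0-a)\ge u(z_i-a)-\epsilon$ for all $a\in k_{i-1}$. Factoring rational functions, we see that the loss increases by at most $\epsilon$.

Now $\omega_k=\bigwedge_{i\le k}d(z_i-a_i)$ for any $a_i\in k_{i-1}$, which gives $\ge$ in (2). Conversely, $\partial/\partial z_i$ has loss at most $\rho_i$ on $k_{i-1}(z_i)$. Extend it to a derivation $\partial_i$ of $\mathbb H_u$ with almost the same loss. The matrix $(\partial_iz_j)_{i,j\le k}$ is triangular with determinant $1$. Rescaling the $\partial_i$ gives $\le$.

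(3) For non-zero log $d$-forms $\Omega,\Omega_0$ we have
$$0\le v(\theta_\Omega)=v(\theta_{\Omega_0})+(c-1)\,v(\Omega/\Omega_0).$$
So $v(\Omega/\Omega_0)$ is bounded below as $\Omega$ varies. Choose $\Omega=\bigwedge d\log b_i$ within $\epsilon$ of the infimum. By Cramer's rule, the derivations of $K$ dual to the $d\log b_i$ have loss at most $\epsilon$. They extend to $\mathbb H_v$ with the same loss. Writing $\omega=\sum a_I\,d\log b_I$, we get $v(a_I)\ge v(\omega)-k\epsilon$. Since $u(\omega)\ge\min u(a_I)$ for every $u$, both claims follow. ∎

*Proof of Theorem 3.1.*

**Step 1.** Choose a maximal family of polynomials $\phi_1,\dots,\phi_s$ such that
$$v\Big(\sum a_\beta\phi^\beta\Big)=\min_{a_\beta\ne0}v(\phi^\beta)$$
for all finite sums with complex coefficients. They are algebraically independent, so $s\le d$. Let $\mathcal K$ be the compact set of real valuations $u$ with $\frac12\operatorname{ord}\le u\le v$ on $R$ and $u(\phi_j)=v(\phi_j)$ for all $j$. Every $u\in\mathcal K$ agrees with $v$ on $\mathbb C[\phi_1,\dots,\phi_s]$. We claim that
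$$\text{for each }\psi\in K^\times,\quad u(\psi)=v(\psi)\ \text{ for all }u\in\mathcal K\text{ near }v.\tag{3.1}$$

We may assume $\psi\in R$. By maximality, applied to a truncation of $\psi$, there is a sum $Q=\sum_{k\le m}P_k(\phi)\psi^k$, with $m\ge1$ and $P_m\ne0$, whose non-zero terms have a common value $\gamma<v(Q)$. If $u(\psi)<v(\psi)$, the last term has strictly the least $u$-value, and so $u(Q)<\gamma$. This is impossible near $v$, and (3.1) follows.

In particular, $F$ maps a neighborhood of $v$ in $\mathcal K$ into $\mathcal K$.

**Step 2.** Fix $\omega=\omega_k$, and set $\delta(u)=\max\{0,v(\omega)-u(\omega)\}$. This function is bounded, because $u(\omega)\ge0$. The forms $\omega^{(j)}=(f^j)^*\omega$ satisfy a non-trivial linear relation over $K$. Isolate its last term of least $v$-value. We obtain
$$\omega^{(m)}=\sum_{j<m}a_j\omega^{(j)}+\omega',\qquad v(a_j\omega^{(j)})\ge v(\omega^{(m)}),\quad v(\omega')>v(\omega^{(m)}).$$
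For $u\in\mathcal K$ near $v$, we have $u(a_j)=v(a_j)$ by (3.1), and $u(\omega')\ge v(\omega^{(m)})$ by Lemma 3.2(3). Lemma 3.2(1) then gives $c^m\delta(F^mu)\le\max_{j<m}c^j\delta(F^ju)$. Hence
$$\delta(F^mu)\le c^{-1}\max_{j<m}\delta(F^ju).\tag{3.2}$$

Choose a compact neighborhood $U$ of $v$ in $\mathcal K$, with $F(U)\subseteq\mathcal K$, on which (3.2) holds for each $k=1,\dots,d$. The sets
$$U_n=\{F^nu:\ u,Fu,\dots,F^nu\in U\}$$
are compact and decreasing. Their intersection satisfies $U_\infty\subseteq F(U_\infty)$. By (3.2), $\sup_{U_\infty}\delta\le c^{-1}\sup_{U_\infty}\delta$. So every $u\in U_\infty$ satisfies $u(\omega_k)\ge v(\omega_k)$ for all $k$.

**Step 3.** We show that $U_\infty=\{v\}$. Suppose that $u\in U_\infty$ agrees with $v$ on $\mathbb C(z_1,\dots,z_{k-1})$. By Lemma 3.2(2), $\rho_k(u)\ge\rho_k(v)$. The restrictions of $u$ and $v$ to polynomials in $z_k$ are points of the Berkovich line over the completion of this field. They are comparable, since $u\le v$, and their radii are $e^{-\rho_k(u)}\le e^{-\rho_k(v)}$. The radius is strictly increasing for the order of seminorms on the line [Jon, §3], so the two points coincide. By induction and density, $u=v$.

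By compactness, $U_n\subseteq F^{-1}(U)$ for some $n$. The neighborhood $U'=\{u:u,Fu,\dots,F^nu\in U\}$ of $v$ is therefore forward invariant, and all its orbits converge to $v$. It contains $v_B$ as soon as a suitable finite set of functions consists of monomials in $B$. Then $F^jv_B\to v$, and (3.1) concludes the proof. ∎

### 3.2 Main Theorem

**Theorem 3.3.** *In the notation of Theorem 1.2, if $J\notin\mathfrak p$, then $f$ admits a rigidification.*

*Proof.* If $c>1$, then $\mathfrak p=0$, and the standard part $v$ of $V$ satisfies the hypotheses of Theorem 3.1. Apply Lemmas 2.2 and 1.1.

If $c=1$, then $\operatorname{ord}(\varphi^n\phi)\le V(\phi)$ for $\phi\notin\mathfrak p$. The increasing limit $v_0=\lim\operatorname{ord}\circ\varphi^n$ is a semivaluation with values in $\mathbb N\cup\{\infty\}$. It satisfies $v_0\circ\varphi=v_0$, $v_0(J)<\infty$, and $v_0(x)=1$ for some coordinate $x$.

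Set $B^0=R$, and let $B^{m+1}$ be the localization of $B^m[\mathfrak m_{B^m}/x]$ at $\{v_0>0\}$. Each $(B^m,x)$ is a chart. The element $\varphi(x)/x$ is a unit of $B^1$, so by induction $\varphi$ is a local endomorphism of every $B^m$. For $m>v_0(J)$, the element $J/x^{v_0(J)}$ is a unit, and the chart is rigid. ∎

*Proof of Theorem C.* The prime $\mathfrak p\ne\mathfrak m$ satisfies $\varphi^{-1}(\mathfrak p)=\mathfrak p$. It defines an invariant subvariety of positive dimension, so $J\notin\mathfrak p$. ∎

*Proof of Corollary D.* Consider polynomial maps $g$ of a fixed large degree with the given $k$-jet. Their $1$-jets at any $d+1$ distinct non-zero points $p_0,\dots,p_d$ can be prescribed freely. The conditions $g(p_i)=p_{i+1}$ for $i<d$, and $\det dg_{p_i}=0$ for $i\le d$, have codimension $d^2+d+1$. The points depend on only $d^2+d$ parameters. So a general $g$ has no such orbit.

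A general $g$ is also finite. Since it is contracting, the orbit of any small $p\ne0$ consists of distinct non-zero points. Hence the functions $(\det dg)\circ g^i$, $0\le i\le d$, generate an ideal containing a power of $\mathfrak m$. By Nakayama's lemma, this persists for all germs with the same $l$-jet, for $l$ large. It implies the hypothesis of Theorem C. ∎

## 4 Rigidification in Dimension 3

### 4.1 Gluing Charts

Let $d=3$. Let $(B_1,x')$ be a rigid chart, with $x'$ non-empty, regular system of parameters $(x',y)$ and residue field $L$. Residues are denoted by a bar. Write
$$\varphi(x_i')=h_i\prod_j(x_j')^{C_{ij}},\qquad h_i\in B_1^\times,\qquad |C_i|=\sum_jC_{ij}.$$

**Lemma 4.1.** *Let $v$ be a stable valuation on $L$ with $v\circ\varphi=cv$. Assume:*

- *(a) $C_{ii}\ge c$ for all $i$, and $v(\bar h_i)\ge0$ whenever $|C_i|=c$.*
- *(b) If $y$ is non-empty, then $x'$ and $y$ are single elements, $v$ is divisorial, and $\varphi(y)=ay+bx'$ with $a,b\in B_1$. Moreover, either $a=0$, or $c=1$ and $a$ is a unit with $v(\bar a)\ge0$.*

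*Then an iterate of $f$ has a rigid chart which localizes to $B_1$, and whose image in $L$ is a chart adapted to $v$.*

*Proof.* The assumptions are preserved by iteration, and by multiplying $x'$ and $y$ by units.

**Step 1.** Realize $B_1$ as the local ring of a model along a subvariety $Z_1$, so that the divisors defined by $x'$ and $y$ have simple normal crossings. Let $B^0$ be the local ring of the model at the center of $v$ on $Z_1$. We may assume that $(x',y)$ generates the ideal $\mathfrak q$ of $Z_1$ in $B^0$.

Apply stability to a set $S$ containing:

- generators of $B^0/\mathfrak q$ over $R$, up to localization, and a non-zero element of its maximal ideal;
- the $\bar h_i$, and $\bar a$ if $a\ne0$;
- the residues of the unit factors of $J$ and $J_{B^0}$ in $B_1$.

We obtain a chart $(B_2,x'')$ of $L$. Replace $\varphi$ by an iterate preserving $B_2$ and its monomials. The new $\bar h_i$, the new $\bar a$ and the new residue of the unit factor of $J$ are products of iterated images of the old ones. So they are monomials in $B_2$.

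Set $\tau=\prod_jx_j''$. If the original $c$ is an integer, $\varphi$ multiplies exponents in $B_2$ by the multiplier. Otherwise $C_{ii}>c$, while the exponents of $\varphi^n(\tau)$ are $O(c^n)$. After a further iteration, we can thus assume that for each $i$, in $B_2$,
$$\tau^{|C_i|}/\varphi(\tau)\ \text{ is divisible by }\tau,\quad\text{or it is a unit and }\bar h_i\in B_2.\tag{4.1}$$
We also have $\bar a\in B_2$.

The ring $B^0/\mathfrak q$ is regular of dimension at most $2$, so $B_2$ is obtained from it by quadratic transforms. Perform the same blow-ups on $B^0$. We get a regular local ring $B$ that localizes to $B_1$ and has image $B_2$ in $L$. Replace $x',y$ by their strict transforms. This changes them, and $J_{B^0}$, by factors whose residues are monomials, so the preceding properties persist. Lift $x''$ to $B$.

Call an element *admissible* if it is $(x')^\alpha$ times a unit of $B_1$ whose residue is a monomial in $B_2$. Admissible elements form a $\varphi$-stable group containing $J$, $J_B$, $x'$ and $x''$. A divisor in $B$ of an admissible element of $B$ is admissible.

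**Step 2.** Let $B^{(M)}$ be the regular local ring obtained from $B$ by replacing the parameters $x',y$ with $x'/\tau^{M^2}$, $y/\tau^M$. We take monomials in $(x'/\tau^{M^2},x'')$. Set $B_\infty=\bigcup_MB^{(M)}\subseteq B_1$. The kernel of $B_\infty\to B_2$ is stable under division by $\tau$. Therefore
$$\psi\in B_\infty[1/\tau],\ \ \bar\psi\in B_2\quad\Longrightarrow\quad\psi\in B_\infty.\tag{4.2}$$
In particular, each admissible element of $B$ is a monomial in $B^{(M)}$ for large $M$.

Write an element $\psi\in B$ as $\phi_1/\phi_2$, with $\phi_1,\phi_2\in R$ coprime. Every prime factor of $\phi_2$ in $B$ is exceptional over $R$, hence divides $J_B$. So $\phi_2$ is admissible, and so is $\varphi(\phi_2)\in R$. It follows that
$$\varphi(\psi)\in B_1\cap B_\infty\big[1/(\tau\textstyle\prod_i x_i')\big]=B_\infty[1/\tau].$$
By (4.2), $\varphi(\psi)\in B_\infty$. Thus, for large $M$, $\varphi$ maps $B$ locally into $B^{(M)}$. By (4.2) again, the $h_i$ and $\varphi(x_j'')$ are monomials in $x''$ there.

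It remains to consider the new parameters. We have
$$\varphi\Big(\frac{x_i'}{\tau^{M^2}}\Big)=h_i\Big(\frac{\tau^{|C_i|}}{\varphi\tau}\Big)^{M^2}\prod_j\Big(\frac{x_j'}{\tau^{M^2}}\Big)^{C_{ij}}.$$
By (4.1), for large $M$ this is a monomial in the maximal ideal of $B^{(M)}$.

If $y$ is present, we can choose $b\in B_\infty[1/\tau]$, and either $a=0$, or $c=1$ and $a\in B_\infty$. Up to a unit, $\varphi(y/\tau^M)$ equals
$$a\,\frac y{\tau^{cM}}+b\,\tau^{M^2-cM}\frac{x'}{\tau^{M^2}}.$$
This too lies in the maximal ideal for large $M$. Hence $B^{(M)}$ is a rigid chart. ∎

### 4.2 Proof of Theorem A

Let $V,c,\mathfrak p$ be given by Theorem 1.2. By Theorem 3.3, we can assume that $\mathfrak p$ has height $1$ or $2$. Let $V_1$ be $V$ modulo the subgroup of finite values. It is invariant and dominates $R_{\mathfrak p}$. The standard part of $V$ defines a real valuation $v$ on the residue field of $V_1$, with $v\circ\varphi=cv$ and $v(\mathfrak m)=1$.

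We shall find, for an iterate, a rigid chart $B_1$ dominated by $V_1$ to which Lemma 4.1 applies. The resulting chart dominates $R$, and Lemma 1.1 concludes.

By Theorem 1.2(1), all multipliers of $V_1$ are at least $c$. The same property gives the second half of (a) once the first half holds: if $\varphi(x_i')=h_i(x_i')^c$, then $V(h_i)\ge0$. By Abhyankar's inequality there are four cases.

**Case 1: $V_1$ is divisorial.** Its valuation ring is a rigid chart satisfying (a) and (b). The residue field $L$ is the function field of a surface, and we must show that $v$ is stable. This is clear if $v$ is divisorial. If $v$ has rational rank two, then $v=v_B$ in any adapted chart, and Lemma 2.2 applies.

In the remaining case we use Lemma 2.3. The induced map of the surface has non-zero Jacobian. Otherwise it would send the surface into a curve, contradicting the injectivity of $\varphi$ on $L$. A non-zero log $2$-form $\bar\Omega$ on the surface is the residue of a form $\Omega=d\log x'\wedge d\log b_1\wedge d\log b_2$. Then $\overline{\theta_\Omega}=C_{11}\theta_{\bar\Omega}$, so $v(\theta_{\bar\Omega})\ge0$ by Theorem 1.2(3).

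In the other three cases, $\mathfrak p$ defines a curve. The residue field of any chart dominated by $V_1$ is finite over $\operatorname{Frac}(R/\mathfrak p)$. So $v$ is divisorial on it, and $c$ is an integer.

**Case 2: $V_1$ is real of rational rank two.** Lemma 2.2 gives a rigid chart for an iterate, with $y$ empty. The non-negative $2\times2$ matrix $C$ has a positive eigenvector with rationally independent entries, and eigenvalue $\lambda\ge c$. If $\lambda^2\in\mathbb Q$, then $C^2=\lambda^2\operatorname{Id}$. Otherwise $C$ is primitive and $\lambda>c$, so the diagonal entries of $C^n$ eventually exceed $c^n$. In both cases (a) holds for an iterate.

**Case 3: $V_1$ has rank two.** It is composed of a divisorial valuation $\operatorname{ord}_E$ and a divisorial valuation $\mu$ on $E$. By Theorem 1.2(2), their multipliers satisfy $\lambda_1\ge\lambda_2\ge c$. Let $s$ be an equation of $E$ at the center of $V_1$ on a model, and write $\varphi(s)=hs^{\lambda_1}$.

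Suppose $\lambda_1=\lambda_2=\lambda$. Choose $\phi\in R$ with $\operatorname{ord}_E\phi=k>0$. The function $\phi_n=\varphi^n(\phi)/s^{k\lambda^n}$ is regular at the center of $V_1$, so
$$0\le\lambda^{-n}\mu(\bar\phi_n)=\mu(\bar\phi_0)+nk\,\mu(\bar h)/\lambda\qquad\text{for all }n.$$
Thus $\mu(\bar h)\ge0$.

Lemma 4.1 therefore applies to the valuation ring of $\operatorname{ord}_E$ and to $\mu$, whether or not $\lambda_1=\lambda_2$. It produces a rigid chart for some $\varphi^N$, dominated by $V_1$, with $y$ empty. The matrix of this chart is triangular with diagonal $(\lambda_1^N,\lambda_2^N)$. So it satisfies (a) with respect to $v$.

**Case 4: $V_1$ has rational rank one and is not divisorial.** Lemma 2.3 gives a rigid chart with parameters $(x',y)$, which satisfies (a). If $x'$ divides $\varphi(y)$, then (b) holds with $a=0$.

Otherwise apply (2.1) with $j=0$. The Jacobian is a monomial, so $e=1$. Hence $\varphi(y)=ay+bx'$ with $a$ a unit. Take $t\in\mathfrak m\setminus\mathfrak p$, an integer $M\ge0$, and
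$$\Omega=d\log x'\wedge d\log(1+y/t^M)\wedge d\log t.$$
Then $\theta_\Omega$ is a unit of $B_1$, with residue
$$C_{11}\,\bar a\,\Big(\frac{\bar t}{\varphi\bar t}\Big)^M\frac{d\log\varphi\bar t}{d\log\bar t}.$$
The last factor has value $0$. Theorem 1.2(3) gives $v(\bar a)\ge(c-1)Mv(\bar t)$ for all $M$. Hence $c=1$ and $v(\bar a)\ge0$, which is (b). ∎

## 5 Counterexamples

### 5.1 Linear Recurrences

Fix a rigidification $(\pi,Z,N)$ of $f$. Let $p\in Z$ be a point whose whole orbit stays in the open set where the conditions of the definition hold; a very general point will do. For $\psi\in K^\times$, write $\psi_n=\psi\circ f^n\circ\pi$.

**Lemma 5.1.** *Let $h\in R\setminus\{0\}$ satisfy $f^j(\{h=0\})\subseteq\mathcal C(f)$ for all $j\ge1$. Let $\psi$ be a quotient of products of factors of $h$. Then the divisor of each $\psi_n$ at $p$ is supported on $\Delta$. For every germ $H$ of prime divisor at $p$, the sequence $\operatorname{ord}_H\psi_n$ satisfies a linear recurrence.*

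*Proof.* Suppose that $h_n$ vanishes on some $H\not\subseteq\Delta$. Then so does $J_j$ for every $j>n$. By the chain rule,
$$\big((\det d\pi)\circ\hat f^k\big)\det d\hat f^k=\det d\pi\prod_{j<kN}J_j.$$
The order of the right side along $H$ tends to infinity with $k$. But $\hat f^k$ is a local biholomorphism at general points of $H$. So the order of the left side is at most the maximal multiplicity of $\det d\pi$ near $\pi^{-1}(0)$. This is a contradiction.

The first claim follows. The vector $m_n$ of orders of $\psi_n$ along the components of $\Delta$ then satisfies $m_{n+N}=Am_n$, where $A$ is the matrix of $\hat f^*$ on these components. ∎

Set $u=\operatorname{ord}_H$. For a meromorphic $k$-form, let $u$ denote its order as a section of $\Omega^k(\log H)$. Log forms have non-negative order.

**Lemma 5.2.** *Let $t_n,a_n,b_n$ be non-zero meromorphic functions, set $w_n=a_n/b_n$, and suppose*
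$$a_{n+1}=b_n^7,\qquad b_{n+1}=t_n\frac{w_n^7}{(1+w_n)^{14}},\qquad u(t_n)=3^n\tau,\quad\tau>0.$$
*Suppose there are log forms $\eta_n$ such that $\eta_n\wedge dt_n=0$, $\eta_n\wedge da_n\wedge db_n\ne0$, and $\eta_{n+1}$ is $\eta_n$ times a function of order $0$. Then $u(a_n)$, $u(b_n)$ and $u(1+w_n)$ do not all satisfy linear recurrences.*

*Proof.* **Step 1.** We first bound the cancellations. Set $\Omega_n=\eta_n\wedge d\log w_n\wedge d\log b_n$ and $\ell_n=u(\Omega_n)\ge0$. A direct computation gives
$$\ell_{n+1}=\ell_n+u(1-w_n)-u(1+w_n).$$
The forms $\pm w_n\Omega_n/(1\pm w_n)$ are log forms. So $0\le u(1\pm w_n)\le\ell_n$ when $u(w_n)=0$, while $\ell_{n+1}=\ell_n$ otherwise. Hence $\ell_n\le2^n\ell_0$, and
$$u\big(w_n/(1+w_n)^2\big)=|u(w_n)|+O(2^n).$$
The rational numbers $\xi_n=7^{-n}u(a_n)$ therefore satisfy
$$\xi_{n+2}=|\xi_n-\xi_{n+1}|+\epsilon_n,\qquad\epsilon_n\sim\frac\tau7\Big(\frac37\Big)^n.\tag{5.1}$$
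From now on $n$ is large, so that $\epsilon_n,\xi_n>0$. For $m_n=\max(\xi_n,\xi_{n+1})$ we have $m_n/2\le m_{n+1}\le m_n+\epsilon_n$. So $m_n$ is bounded, and $2^nm_n$ is bounded away from $0$.

**Step 2.** Suppose that the three sequences are linearly recurrent. By the Skolem–Mahler–Lech theorem, the zero sets of $u(w_n)$ and $u(1+w_n)$ are eventually periodic. Now $u(w_n)<0$ exactly when both are non-zero. So the sign of $\xi_n-\xi_{n+1}$ is eventually periodic. With $X_n=(\xi_n,\xi_{n+1})^T$, equation (5.1) becomes
$$X_{n+1}=U_nX_n+\begin{pmatrix}0\\ \epsilon_n\end{pmatrix},\qquad U_n=\begin{pmatrix}0&1\\ \sigma_n&-\sigma_n\end{pmatrix},$$
where $\sigma_n=\pm1$ is periodic. In particular $\epsilon_n$ is a rational linearly recurrent sequence.

Since $\|U_n^{-1}\|_\infty=2$, we can set
$$X_n'=X_n+\sum_{k\ge n}U_n^{-1}\cdots U_k^{-1}\begin{pmatrix}0\\ \epsilon_k\end{pmatrix}=X_n+O\big((3/7)^n\big).$$
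The terms of this series form a rational linearly recurrent sequence, so its sum is rational. We have $X_{n+1}'=U_nX_n'$, so $X_n'=(\xi_n',\xi_{n+1}')^T$ has bounded denominators. It is non-zero, by the lower bound on $m_n$.

Since $\xi_n'-\xi_n\to0$, we eventually have $\xi_n'\ge0$, and hence $\xi_{n+2}'=|\xi_n'-\xi_{n+1}'|$. This is the Euclidean algorithm. It ends in a cycle $0,q,q,0,q,q,\dots$ with $q>0$.

Take $n$ large with $\xi_n'=0$. For $m=n+3k$ we have $\xi_m<\xi_{m+1}$, so (5.1) gives
$$\xi_{m+3}=|\xi_m-\epsilon_m|+\epsilon_{m+1}\ge\xi_m-\epsilon_m.$$
Also $\xi_n\ge\epsilon_{n-2}$. Thus $\xi_{n+3k}\ge\epsilon_{n-2}-\sum_{j\ge n}\epsilon_j$ for all $k$. This bound is positive, because $49/9>7/4$. It contradicts $\xi_{n+3k}\to0$. ∎

### 5.2 Proof of Theorem B and Further Examples

*Proof of Theorem B.* Let $f$ be the germ in the statement. Set $a=x/z$, $b=y/z$ and $w=a/b$. Then
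$$t\circ f=t^3,\qquad a\circ f=b^7,\qquad b\circ f=tw^7/(1+w)^{14}.$$
This map of $(t,a,b)$ is dominant. The last three components of $f$ are homogeneous of degree $25$ in $(x,y,z)$, so $f$ is dominant too.

The germ $f$ sends $\{h=0\}$ into the $t$-axis, which is invariant and critical. The functions $a$, $b$ and $1+w$ are quotients of factors of $h$. Suppose $f$ has a rigidification, and let $H$ be a component of $\{t\circ\pi=0\}$ at $p$. Then Lemma 5.1 contradicts Lemma 5.2, applied with $\eta_n=d\log t_n$.

For $d>4$, let $f$ act by squaring on the additional coordinates. The proof is unchanged. ∎

For the last two examples, let $g$ be a dominant rational self-map of $\mathbb P^{d-1}$, with homogeneous lift $G$. Let $h$ be a homogeneous polynomial divisible by $\det dG$, and by the numerators and denominators of finitely many prescribed rational functions. The superattracting germ $f=hG$ sends its critical set $\{h=0\}$ to the origin. So it satisfies the hypothesis of Theorem C, and Lemma 5.1 applies to the prescribed functions.

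**Example 5.3.** *In dimension $5$, there is a germ as in Theorem C for which $Z$ is never a point.* Take
$$g(s,T,a,b)=\Big(s+1,\ T^3+s,\ b^7,\ \frac{w^7}{T(1+w)^{14}}\Big),\qquad w=a/b,$$
and prescribe $a$, $b$ and $1+w$. Suppose $Z=\{p\}$. Since $s_0\circ\hat f=s_0+N$, the function $s_0$ is not holomorphic at $p$. Let $H$ be a component of its polar divisor, so that $u(s_n)=u(s_0)<0$.

The log forms $\eta_n=d\log s_n\wedge d\log T_n$ are proportional, and $u(\eta_{n+1}/\eta_n)=3u(T_n)-u(T_{n+1})$. If $3u(T_n)=u(s_0)$ for all $n$, then $u(\eta_n)\to-\infty$, which is impossible. Hence $u(T_{n+1})=3u(T_n)<0$ for all large $n$. After shifting indices, Lemma 5.2 applies with $t_n=1/T_n$, and contradicts Lemma 5.1.

**Example 5.4.** *In dimension $3$, there is a superattracting germ that is not birationally conjugated to a rigid germ.* Rational maps of $\mathbb P^2$ without holomorphic fixed points appear in [Iva]; here we must rule out all modifications. Take
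$$g(a,b)=\big(b,\ 2b+(a-b)Q\big),\qquad Q=(1+a^3)/b^2,$$
and prescribe $a$, $1+a$, $w=a/b$ and $1-w$. Suppose $Z=\{p\}$ and $N=1$. We omit $\pi$ from the notation.

If $\psi$ and one of $1\pm\psi$ are monomials in local coordinates, then $\psi$ or $1/\psi$ is holomorphic. So $a$ and $w$ have values in $\mathbb P^1$ at $p$, and these values are unchanged by composition with $f$. In particular $a(p)=b(p)$. We have
$$1/(w\circ f)=2+(w-1)Q.$$
This excludes $a(p)\in\mathbb C^*$, so $a(p)\in\{0,\infty\}$. If $w(p)\ne0$, then $Q(p)=\infty$, and the same identity forces $w(p)=1$. Let $u$ be the order of vanishing at $p$. Two cases remain.

Suppose $w(p)=1$. For $\Omega=d\log a\wedge d\log b$, the quotient $f^*\Omega/\Omega$ is a unit times $Q$. Hence $u((f^n)^*\Omega)\to-\infty$, which is impossible for log forms.

Suppose $w(p)=0$. Then $b\circ f$ is a unit times $bQ$. If $b(p)=0$, this gives $(b\circ f)(p)=\infty$, a contradiction. If $b(p)=\infty$, the positive integers $m_n=-u(a_n)$ satisfy $m_{n+2}=3m_n-m_{n+1}$. The characteristic roots $(-1\pm\sqrt{13})/2$ are conjugate, and the dominant one is negative. So $m_n$ changes sign, again a contradiction.
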